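\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\fa{\mathfrak a}
\def\w{\wedge}
\def\tr{\operatorname{tr}}

\begin{document}

\title[The Calabi problem for LCK manifolds with potential]{On the Calabi problem for locally conformally K\"ahler manifolds with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Calabi--Yau theorem for compact locally conformally K\"ahler (LCK) manifolds with potential of complex dimension at least $3$: in each Lee class, every smooth volume form is proportional to the volume form of exactly one LCK metric with potential. The same holds for surfaces contained in linear Hopf manifolds. In dimension at least $3$, when the first Betti number is $1$, LCK metrics with potential are in bijection with volume forms. Such results were known for Vaisman manifolds and volume forms invariant under the Lee and anti-Lee flows. The main step is a Harnack inequality for positive automorphic plurisubharmonic functions of bounded Monge--Amp\`ere density.
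\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following counterpart of the Calabi--Yau theorem, due to Ornea and Verbitsky.

\begin{thm}\cite{OV-CY}\label{thm:OV}
On a compact Vaisman manifold, a suitably normalized Vaisman metric is determined by its Lee class and its volume form. Given a Lee class $\fa$, each volume form invariant under the Lee and anti-Lee flows is the volume form of such a metric whose Lee class is a positive multiple of $\fa$.
\end{thm}

Let $M$ be a compact connected complex manifold of dimension $n\ge2$. A Hermitian form $\omega$ on $M$ is {\it locally conformally K\"ahler} (LCK) if $d\omega+\theta\w\omega=0$ for a closed $1$-form $\theta$. We call $\theta$ the {\it Lee form} and $[\theta]\in H^1(M,\R)$ the {\it Lee class}; this sign is opposite to the one in \cite{AD}. To any closed real $1$-form $\theta$ we attach the $(1,1)$-form
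\begin{equation}\label{omega-theta}
\omega_\theta:=d\theta^c+\theta\w\theta^c .
\end{equation}
On a covering where $\theta=d\log\phi$, it equals $\phi^{-1}dd^c\phi$. If $\omega_\theta>0$, then $\omega_\theta$ is LCK with Lee form $\theta$, and we call it an {\it LCK metric with potential}. Thus the conformal factor will always be normalized by the automorphic potential $\phi$. We write
$$\mathcal P(M):=\{[\theta]\in H^1(M,\R):\ d\theta=0,\ \omega_\theta>0\}.$$
Up to a constant factor, the Vaisman metrics are the metrics $\omega_\theta$ with parallel Lee form.

The manifolds with $\mathcal P(M)\ne\emptyset$ are well understood. Recall that a {\it linear Hopf manifold} is the quotient of $\C^N\setminus\{0\}$ by a linear map whose eigenvalues all have modulus $>1$.

\begin{thm}\cite{OV-pot,OV-Lee,OV-book}\label{thm:embedding}
Suppose that $n\ge3$ and $\mathcal P(M)\neq\emptyset$. Then $M$ embeds holomorphically in a linear Hopf manifold, and $\mathcal P(M)$ is an open half-space bounded by a hyperplane through the origin.
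\end{thm}

The volume form of a Vaisman metric is always invariant under the Lee and anti-Lee flows, and this symmetry reduces Theorem~\ref{thm:OV} to the transverse Calabi--Yau theorem of \cite{EK}. For general volume forms, and on manifolds with no Vaisman metric such as the non-diagonal Hopf manifolds, the Calabi problem takes the following form. Given $\fa\in\mathcal P(M)$ and a volume form $\mu$, find $\theta\in\fa$ and a constant $\lambda>0$ such that
\begin{equation}\label{CY}
\omega_\theta>0,\qquad \omega_\theta^n=\lambda\mu .
\end{equation}
As far as we know, this problem has remained open even on the standard Hopf manifold. A conformal Monge--Amp\`ere equation on Vaisman manifolds was first studied, with regard to uniqueness, in \cite{OV-EW}. The Hermitian Calabi--Yau theorem of Tosatti--Weinkove \cite{TW1} prescribes any volume form, but it does not preserve the LCK condition. For recent work on LCK manifolds with vanishing first Bott--Chern class, see \cite{BO}.

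\bigskip
We solve \eqref{CY} with no symmetry assumption.

\begin{thm}\label{thm:A}
Let $M$ be a compact connected complex manifold of dimension $n\ge2$ and let $\fa\in\mathcal P(M)$. If $n=2$, assume that $M$ embeds in a linear Hopf manifold. Then, for every smooth positive volume form $\mu$, there is a unique pair $(\theta,\lambda)$ with $\theta\in\fa$ which solves \eqref{CY}. Moreover,
\begin{equation}\label{minmax}
\lambda=\max_{\theta'}\,\min_M\frac{\omega_{\theta'}^n}{\mu}=\min_{\theta'}\,\max_M\frac{\omega_{\theta'}^n}{\mu},
\end{equation}
where $\theta'$ runs over the forms in $\fa$ with $\omega_{\theta'}>0$.
\end{thm}

According to \cite{OV-book}, the extra assumption for $n=2$ follows from the global spherical shell conjecture, a proof of which is proposed in \cite{GSS}. We do not use that work. As in Theorem~\ref{thm:OV}, the constant $\lambda$ can be absorbed by rescaling the Lee class.

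\begin{thm}\label{thm:B}
In the setting of Theorem~\ref{thm:A}, suppose that $s\fa\in\mathcal P(M)$ for all $s>0$, as is always the case if $n\ge3$. Then $\mu$ is the volume form of exactly one LCK metric with potential whose Lee class is a positive multiple of $\fa$. In particular, if $n\ge3$ and $b_1(M)=1$, the map $\omega\mapsto\omega^n$ is a bijection from the LCK metrics with potential onto the smooth positive volume forms.
\end{thm}

In Calabi's original formulation, Theorem~\ref{thm:A} says that every representative of the first Bott--Chern class is the Chern--Ricci form of a unique LCK metric with potential in each Lee class; see Corollary~\ref{c:ricci}.

\bigskip
Our approach comes from the work of Apostolov--Dloussky \cite{AD} on the Lee classes of complex surfaces. In the proof of \cite[Thm.~4.1]{AD} they study the trace of the twisted operator $f\mapsto\phi^{-1}dd^c(f\phi)$. They show that its principal eigenvalue vanishes, and they use the positive eigenfunction $f$ to select a new representative $\theta+d\log f$ of the class, for which the form \eqref{omega-theta} is zero. We apply the same idea to the {\it determinant} of this operator. Equation \eqref{CY} is then the eigenvalue problem
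$$(dd^c\phi)^n=\lambda\,\phi^n\mu$$
for a positive automorphic function $\phi$, and \eqref{minmax} is the usual characterization of a principal eigenvalue. Related eigenvalue problems occur in convex geometry \cite{Lions,CW} and, with Dirichlet conditions, in pluripotential theory \cite{BZ}.

The maximum principle gives uniqueness and openness, as in the linear theory. What does not carry over is the positivity of the eigenfunction: a limit of potentials might vanish on an open set. The functions $\log\phi$ have no a priori $L^1$ bound, which distinguishes \eqref{CY} from the equations with linear gradient terms in \cite{TW2}, and there is no local estimate (Remark~\ref{r:local}). Our main technical result is a global Harnack inequality, Theorem~\ref{thm:harnack}. Its proof starts with B{\l}ocki's use of the Alexandrov maximum principle \cite{Blocki,Sz}. The central step is a two-point maximum principle along a holomorphic flow, in the spirit of Ishii--Lions \cite{IL}, with a test function suggested by Kiselman's minimum principle \cite{Kiselman}. As in \cite{GPT}, the test function involves the solution of an auxiliary Monge--Amp\`ere equation.

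\section{Preliminaries}\label{s:prelim}

For a real $1$-form $\eta$ we put $\eta^c=\frac i2(\eta^{0,1}-\eta^{1,0})$, and $d^cf=(df)^c$. Thus $dd^c=i\partial\bar\partial$. We view real $(1,1)$-forms as Hermitian forms on $T^{1,0}M$, so that $(\eta\w\eta^c)(v)=|\eta^{1,0}(v)|^2$. For a function $\psi$ on $M$,
\begin{equation}\label{change}
\omega_{\theta+d\psi}=\omega_\theta+dd^c\psi+\theta\w d^c\psi+d\psi\w\theta^c+d\psi\w d^c\psi .
\end{equation}

\begin{lem}\label{l:comparison}
Let $\theta$ and $\theta'$ be cohomologous, with $\omega_\theta>0$ and $\omega_{\theta'}>0$. Then
$$\min_M\ \omega_{\theta'}^n/\omega_\theta^n\ \le\ 1\ \le\ \max_M\ \omega_{\theta'}^n/\omega_\theta^n .$$
If the ratio is constant, then $\theta'=\theta$.
\end{lem}

\begin{proof}
Write $\theta'=\theta+d\psi$. By \eqref{change}, $\omega_{\theta'}\le\omega_\theta$ at a maximum of $\psi$, and $\omega_{\theta'}\ge\omega_\theta$ at a minimum. This gives the inequalities. If the ratio is constant, it equals $1$. With $\omega_s=(1-s)\omega_\theta+s\omega_{\theta'}$ we then have
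$$0=\int_0^1\tr_{\omega_s}\big(dd^c\psi+\theta\w d^c\psi+d\psi\w\theta'^c\big)\,ds .$$
This is a linear elliptic equation for $\psi$ with no term of order zero. By Hopf's maximum principle, $\psi$ is constant.
\end{proof}

If $\omega_\theta>0$, the linearization of $\psi\mapsto\log\omega_{\theta+d\psi}^n$ at $\psi=0$ is
$$L_\theta f=\tr_{\omega_\theta}\big(dd^cf+\theta\w d^cf+df\w\theta^c\big).$$
Up to the term $nf$, this is the trace of the twisted operator mentioned in the Introduction. Fix $\nu\in(0,1)$, and let $C_0^{2,\nu}(M)$ be the space of $C^{2,\nu}$ functions of zero mean for a fixed volume form.

\begin{lem}\label{l:linear}
The map $C_0^{2,\nu}(M)\times\R\to C^\nu(M)$, $(f,e)\mapsto L_\theta f-e$, is an isomorphism.
\end{lem}

\begin{proof}
The map has the same index as $L_\theta$, namely zero. If $L_\theta f=e$, evaluation at a maximum and at a minimum of $f$ gives $e=0$. Then $f$ is constant by Hopf's principle, so $f=0$.
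\end{proof}

\section{Submanifolds of Hopf manifolds}\label{s:cone}

From now on, $M$ is a submanifold of a linear Hopf manifold $(\C^N\setminus\{0\})/\langle\mathsf A\rangle$. By Theorem~\ref{thm:embedding}, this covers all cases of Theorem~\ref{thm:A}. Let $X\subset\C^N\setminus\{0\}$ be a connected component of the preimage of $M$. As $X$ cannot be compact, its stabilizer is generated by a positive power $\gamma$ of $\mathsf A$, and $M=X/\langle\gamma\rangle$. The next lemma is known \cite{OV-cone}; we include a short proof.

\begin{lem}\label{l:cone}
There are linear coordinates on $\C^N$ and positive integers $q_j$ such that the maps $\Phi_\zeta={\rm diag}(e^{q_1\zeta},\dots,e^{q_N\zeta})$, $\zeta\in\C$, commute with $\gamma$ and preserve $X$.
\end{lem}

\begin{proof}
By the Remmert--Stein theorem, $X\cup\{0\}$ is analytic. Let $I\subset\mathcal O_0$ be the ideal of its germ at $0$, and let $\mathsf G\subset{\rm GL}_N(\C)$ be the Zariski closure of $\langle\gamma\rangle$, a commutative group. The image of $I$ in each finite-dimensional space $\mathcal O_0/\mathfrak m^d$ is invariant under $\gamma$, hence under $\mathsf G$. Since $I=\bigcap_d(I+\mathfrak m^d)$, the group $\mathsf G$ preserves the germ. Negative powers of $\gamma$ contract $X$ to $0$ and commute with $\mathsf G$, so $\mathsf G$ preserves $X$.

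The group $\mathsf G$ contains the semisimple part ${\rm diag}(\alpha_j)$ of $\gamma$. It therefore contains every diagonal matrix whose entries satisfy all the relations $\prod x_j^{e_j}=1$, $e_j\in\mathbb Z$, satisfied by the $\alpha_j$. The corresponding rational system $\sum e_jq_j=0$ has the positive solution $q_j=\log|\alpha_j|$. Hence it has a solution in positive integers.
\end{proof}

Let $\xi=\sum q_jz_j\partial_{z_j}$ be the generator of $\Phi$, and define a proper smooth function $\tau:X\to\R$ by $\sum|z_j|^2e^{-2q_j\tau}=1$. Then
$$\tau\circ\Phi_\zeta=\tau+{\rm Re}\,\zeta,\qquad \xi\tau=\tfrac12 .$$
The form $\beta:=dd^c\tau$ is $\Phi$-invariant and $\xi$ lies in its kernel. It is positive on $\ker\partial\tau$, because $\{\tau=0\}$ is cut out by the unit sphere. Thus $\beta$ is a K\"ahler form on the compact connected orbifold $B=X/\Phi$, of dimension $n-1$. We identify functions and forms on $B$ with their pull-backs to $X$, and call them {\it basic}. The map $\gamma$ induces an automorphism of $B$. For a $(1,0)$-form $\sigma$ and a basic $(n-1,n-1)$-form $\Theta$,
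\begin{equation}\label{basic}
i\sigma\w\bar\sigma\w\Theta=4|\sigma(\xi)|^2\,d\tau\w d^c\tau\w\Theta .
\end{equation}

We need two standard facts about $B$.
\begin{enumerate}
\item[(Y)] If $\beta_1$ is a K\"ahler form on $B$ and $\Theta$ is a smooth positive volume form with $\int_B\Theta=\int_B\beta_1^{n-1}$, there is a smooth basic $f$ with $\beta_1+dd^cf>0$ and $(\beta_1+dd^cf)^{n-1}=\Theta$ \cite{Yau,EK}.
\item[(L)] If $f$ is basic and $dd^cf\ge-K\beta$, then $\int_B(\max f-f)\,\beta^{n-1}\le C(K)$.
\end{enumerate}

For each $j$, the function $\tau\circ\gamma^j-\tau$ is basic, hence bounded, and it is $\ge1$ when $j$ is large. Iterating from a compact fundamental set gives the following comparison. If $t$ is continuous and $t\circ\gamma=t+c$ with $c>0$, there are constants $a\ge1$ and $C$ such that
\begin{equation}\label{growth}
\begin{aligned}
a^{-1}t-C&\le\tau\le at+C&&\text{on }\{t\ge0\},\\
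at-C&\le\tau\le a^{-1}t+C&&\text{on }\{t\le0\}.
\end{aligned}
\end{equation}

\begin{lem}\label{l:lee}
Suppose that $\omega_\theta>0$. Then on $X$ we have $\theta=dt+b$, where $b$ is the real part of a $\gamma$-invariant holomorphic $1$-form on $B$, and $t\circ\gamma=t+c$ with $c>0$.
\end{lem}

\begin{proof}
The manifold $X$ retracts onto a Seifert circle bundle over $B$ whose real Euler class is a non-zero multiple of $[\beta]$. The Gysin sequence gives $H^1(X,\R)=H^1(B,\R)$. By Hodge theory on $B$, the class of $\theta$ on $X$ contains a unique real part $b$ of a holomorphic $1$-form on $B$. Uniqueness gives $\gamma^*b=b$. Hence $\theta=dt+b$ with $t\circ\gamma-t=c$ constant. As $db^c=0$,
$$\omega_\theta=dd^ct+(dt+b)\w(dt+b)^c .$$

If $c=0$, then $\zeta\mapsto e^{t(\Phi_\zeta x)}$ is bounded and strictly subharmonic on $\C$, which is impossible.

Suppose that $c<0$, and apply \eqref{growth} to $-t$. Take a smooth convex function $k$ with $k'=-2a$ near $-\infty$, $k'=-1/(2a)$ near $+\infty$, and $k''\le\varepsilon$. Then $t-k(\tau)\to-\infty$ as $|\tau|\to\infty$. At a maximum of this function,
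$$dt=k'd\tau,\qquad dd^ct\le k'\beta+k''d\tau\w d^c\tau .$$
Since $n\ge2$, there is $v\ne0$ with $k'\partial\tau(v)+b^{1,0}(v)=0$. This vector is not a multiple of $\xi$, so $\beta(v)>0$. We obtain
$$0<\omega_\theta(v)\le k'\beta(v)+k''(k')^{-2}|b^{1,0}(v)|^2 .$$
As $b\w b^c\le C\beta$, the right-hand side is negative for small $\varepsilon$, a contradiction.
\end{proof}

Fix $\fa\in\mathcal P(M)$, with the associated $b$ and $c$. Call a smooth function $u$ on $X$ {\it admissible} if $u\circ\gamma=u+c$ and
$$\omega[u]:=dd^cu+(du+b)\w(du+b)^c>0 .$$
The metrics with potential in the class $\fa$ are exactly the forms $\omega[u]$. Near each orbit of $\Phi$ we can write $b=dy$ with $y$ basic and pluriharmonic. Then $\omega[u]>0$ means that $e^{u+y}$ is strictly plurisubharmonic. Consequently, if $u$ is admissible, so is its circle average
$$\bar u:=\log\Big(\frac1{2\pi}\int_{-\pi}^{\pi}e^{u\circ\Phi_{i\vartheta}}\,d\vartheta\Big).$$
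We fix an admissible function $t$ invariant under the circle $\{\Phi_{i\vartheta}\}$, and put
$$\theta_0=dt+b,\qquad\omega_0=\omega[t],\qquad D=\{0\le t\le c\}.$$
The set $D$ is compact and its translates $\gamma^jD$ cover $X$. Volumes will be measured with $\omega_0^n$. Since $\tau$ is bounded on $D$, we may replace the integral in (L) by $\int_D(\max f-f)\,\omega_0^n$.

\section{A Harnack inequality}\label{s:harnack}

\begin{thm}\label{thm:harnack}
For every $\Lambda>0$ there is a constant $C$ with the following property. If $u$ is admissible and $\omega[u]^n\le\Lambda\,\omega_0^n$, then the function $\psi=u-t$ on $M$ satisfies $\max\psi-\min\psi\le C$.
\end{thm}

\begin{rem}\label{r:local}
There is no local version of this statement. For every $K>0$, the function $u=2K\,{\rm Re}\,z_1+K^{-2}|z_2|^2+\sum_{j\ge3}|z_j|^2$ on $\C^n$ satisfies $\det(u_{j\bar k}+u_ju_{\bar k})=1$. Automorphy alone is not enough either: $\max({\rm Re}\,z_1,0)$ is plurisubharmonic and automorphic under $z\mapsto2z$, and it vanishes on an open set.
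\end{rem}

In this section we write $\omega=\omega[u]$ and normalize $\min\psi=0$, so that $u\ge t$. Unless stated otherwise, constants depend only on $\Lambda$ and on the data fixed in Section~\ref{s:cone}.

\subsection{The set where $\psi$ is small}

\begin{lem}\label{l:abp}
The set $E=\{x\in D:\psi(x)\le1\}$ has volume at least $\delta$, for some constant $\delta>0$.
\end{lem}

\begin{proof}
Take a coordinate ball $\{|z|\le1\}$ centred at a minimum of $\psi$, from a family of charts in which $\omega_0$ and $\theta_0$ are uniformly controlled. For $0<\varepsilon<1$ let $v=\psi+\varepsilon|z|^2$. Then $v(0)=0$ and $v\ge\varepsilon$ on the boundary. Let $P$ be the set of points where $|Dv|<\varepsilon/2$ and the tangent plane to the graph of $v$ lies below the graph over the whole ball. The Alexandrov maximum principle, in the form of \cite[Prop.~11]{Sz}, states that
$$\int_P\det D^2v\ \ge\ c_n\,\varepsilon^{2n},\qquad c_n>0 .$$
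On $P$ we have $D^2v\ge0$, $|D\psi|\le3\varepsilon$ and $\psi\le v\le\varepsilon/2$. Fix $\varepsilon$ small. Then \eqref{change} gives $\omega\ge dd^cv\ge0$ on $P$. Hence $\det D^2v\le C\det(v_{j\bar k})^2\le C$ on $P$, and the volume of $P$ is bounded below.
\end{proof}

\subsection{An estimate along the orbits}

\begin{prop}\label{p:orbit}
There are a constant $K$ and a set $E'\subset D$ of volume at least $\delta/2$ such that $\bar u\le K$ on $E'$.
\end{prop}

\begin{proof}
{\it Step 1: the test function.} Choose $\varepsilon_0>0$ so that $\beta_1:=\beta-\varepsilon_0\,b\w b^c$ is a K\"ahler form on $B$. With $a$ as in \eqref{growth}, choose a smooth function $k$ on $\R$ such that $k'=1/(2a)$ near $-\infty$, $k'=2a$ near $+\infty$, and
\begin{equation}\label{k}
0\le k''\le\min\big(\varepsilon_0/2,\ 1/(8a)\big).
\end{equation}
In particular $1/(2a)\le k'\le2a$ and $k''\le k'/4$. By \eqref{growth}, after adding a constant to $k$, we have $k(t)-\tau\ge|t|/(2a)$. Put
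$$\kappa=\frac2{n+2},\qquad R=2\pi e,\qquad G(r)=-\log\big(1-(r/R)^\kappa\big)\quad(0\le r<R).$$
Then $G(r)\ge(r/R)^\kappa\ge r/R$ and $rG'(r)\ge\kappa(r/R)^\kappa$.

Let $m\ge2R$ be a constant to be fixed in Step 4; until then, no constant $C$ depends on $m$. Let $f$ be a smooth basic function with $\max f=0$, to be chosen in Step 2. Define
$$\ell=k(u)-\tau-f,\qquad r(x,\zeta)=|\zeta|\,e^{\ell(x)/m},$$
and, on the subset $\{r<R\}$ of $X\times\C$,
$$H(x,\zeta)=u(\Phi_\zeta x)-u(x)-m\,G\big(r(x,\zeta)\big).$$
Since $u\ge t$ and $k$ is increasing, $\ell\ge|t|/(2a)$. Therefore
\begin{equation}\label{zeta}
|\zeta|\le r\,e^{-|t(x)|/(2am)} .
\end{equation}

The function $\xi u$ is $\gamma$-invariant. So $|u(\Phi_\zeta x)-u(x)|\le L|\zeta|$ for a number $L$ which depends on $u$. Where $H>0$ we have $L|\zeta|>mG(r)\ge mr/R$. By \eqref{zeta} this forces
$$|t(x)|\le T,\qquad G(r)\le LR/m,$$
where $T$ depends on $u$ and $m$ {\it but not on $f$}. As $H(x,0)=0$, it follows that if $H$ is positive somewhere, then it attains its maximum at a point with $|t(x)|\le T$ and $\zeta\ne0$.

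\smallskip\noindent
{\it Step 2: the choice of $f$.} Choose $J$ such that $\{|t|\le T\}\subset\bigcup_{|j|\le J}\gamma^jD$, and put $a_j=e^{-c|j|/(am)}$. Then $\sum_ja_j\le Cm$. The volume forms $(\gamma^{-j})^*\beta_1^{n-1}$ on $B$ all have the same mass. By (Y), there is $f$ with $\max f=0$ such that $\beta_f:=\beta_1+dd^cf>0$ and
$$\beta_f^{n-1}=\Big(\sum_{|j|\le J}a_j\Big)^{-1}\sum_{|j|\le J}a_j\,(\gamma^{-j})^*\beta_1^{n-1}.$$
Since $\gamma$ preserves $\xi$, formula \eqref{basic} shows that
$$d\tau\w d^c\tau\w(\gamma^{-j})^*\beta_1^{n-1}=(\gamma^{-j})^*\big(d\tau\w d^c\tau\w\beta_1^{n-1}\big).$$
On $\gamma^jD$ this form is at least $C^{-1}\omega_0^n$, because $\omega_0$ is $\gamma$-invariant. Also $c|j|\le|t|+c$ on $\gamma^jD$. Hence
\begin{equation}\label{mass}
d\tau\w d^c\tau\w\beta_f^{n-1}\ \ge\ \frac{e^{-|t|/(am)}}{Cm}\,\omega_0^n\qquad\text{on }\{|t|\le T\}.
\end{equation}

\smallskip\noindent
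{\it Step 3: the maximum principle.} Suppose that $H$ has a positive maximum at $(x,\zeta)$. Near this point write $mG(r)=g(\rho)$, where
$$\rho=m\log|\zeta|+\ell,\qquad g(s)=mG(e^{s/m}).$$
Then $g'=rG'(r)\ge\kappa(r/R)^\kappa$. Put $\sigma=\partial u+b^{1,0}$, so that $\omega=dd^cu+i\sigma\w\bar\sigma$. Let $\Phi$ also denote the holomorphic map $(x,\zeta)\mapsto\Phi_\zeta x$.

Each $v\in T_x^{1,0}X$ has a unique lift $V=v+\eta\,\partial_\zeta$ with $\partial\rho(V)=0$. From $\partial H(V)=0$ we get $\partial(u\circ\Phi)(V)=\partial u(v)$. As $b$ is basic, $(\Phi^*b)(V)=b(v)$. So the inequality $\Phi^*\omega\ge0$ reads
$$dd^c(u\circ\Phi)(V)\ge-|\sigma(v)|^2 .$$
Moreover $dd^c(g(\rho))(V)=g'\,dd^c\ell(v)$, because $\partial\rho(V)=0$ and $\log|\zeta|$ is harmonic. Thus $dd^cH(V)\le0$ for all $v$ gives
\begin{equation}\label{second}
\omega+g'\,dd^c\ell\ge0\qquad\text{at }x .
\end{equation}
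Next, $du\w d^cu\le2i\sigma\w\bar\sigma+2b\w b^c$. By \eqref{k},
\begin{align*}
dd^c\ell&=k'\omega-k'\,i\sigma\w\bar\sigma+k''du\w d^cu-\beta_f-\varepsilon_0\,b\w b^c\\
&\le k'\omega-\tfrac12k'\,i\sigma\w\bar\sigma-\beta_f .
\end{align*}
Inserting this in \eqref{second}, we find
\begin{equation}\label{lower}
\omega\ge w\big(\tfrac12k'\,i\sigma\w\bar\sigma+\beta_f\big),\qquad
w:=\frac{g'}{1+k'g'}\ \ge\ \frac{\kappa}{1+2a}\Big(\frac rR\Big)^\kappa .
\end{equation}

We now use the vector $\xi-\partial_\zeta$, along which $\Phi$ is constant. Since $\xi\tau=\frac12$ and $\xi f=0$, the vanishing of $\partial H$ on this vector means that
$$\xi u+g'\Big(k'\,\xi u-\frac12-\frac m{2\zeta}\Big)=0 .$$
As $b(\xi)=0$ and $|\zeta|<R\le m/2$, it follows that
\begin{equation}\label{first}
|\sigma(\xi)|=|\xi u|=\frac w2\Big|1+\frac m\zeta\Big|\ge\frac{wm}{4|\zeta|}.
\end{equation}
Take the $n$-th power of \eqref{lower}, noting that $\beta_f^n=0$. Then apply \eqref{basic}, \eqref{first}, \eqref{mass} and \eqref{zeta} in turn:
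$$\frac{\omega^n}{\omega_0^n}\ \ge\ \frac1C\,w^{n+2}\,\frac{m^2}{|\zeta|^2}\cdot\frac{e^{-|t|/(am)}}m\ \ge\ \frac mC\cdot\frac{w^{n+2}}{r^2}.$$
Since $\kappa(n+2)=2$, the lower bound for $w$ in \eqref{lower} shows that the last expression is at least $m/C_1$, where $C_1$ is independent of $u$ and $m$. This is impossible if $m>C_1\Lambda$. For such $m$ we conclude that $H\le0$.

\smallskip\noindent
{\it Step 4: conclusion.} We have $dd^cf\ge-\beta_1\ge-\beta$ and $\max f=0$. By (L), $\int_D|f|\,\omega_0^n\le C$. Hence $f\ge-2C/\delta$ on a subset $E'\subset E$ of volume at least $\delta/2$. On $E'$ we also have $u\le c+1$, so $\ell\le C_2$ there, with $C_2$ independent of $u$ and $m$.

Fix $m>\max(2R,C_1\Lambda,C_2)$. If $x\in E'$ and $|\zeta|\le\pi$, then $r(x,\zeta)\le\pi e=R/2$. So $H\le0$ gives
$$u(\Phi_\zeta x)\le c+1+mG(R/2)=:K .$$
Averaging over $\zeta\in[-i\pi,i\pi]$ finishes the proof.
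\end{proof}

\subsection{Proof of Theorem~\ref{thm:harnack}}

Let $\bar\psi=\bar u-t$. Since $t$ is circle-invariant, $e^{\bar\psi}$ is the circle average of $e^\psi$, and so $\bar\psi\ge0$. We first bound $A:=\max\bar\psi$. We may assume that $A\ge4\max(K,c,1)$.

For $x\in X$, the function $\zeta\mapsto e^{\bar u(\Phi_\zeta x)}$ is strictly subharmonic and depends only on ${\rm Re}\,\zeta$. It is therefore strictly convex in ${\rm Re}\,\zeta$. By \eqref{growth} it tends to $0$ at $-\infty$. Thus $2\xi\bar u$ is real and positive, and each level set of $\bar u$ is a graph
$$\{\bar u=s\}=\{\tau+f_s=0\}.$$
Here $f_s$ is basic and smooth in all variables, and $\partial_sf_s=-1/(2\xi\bar u)$, evaluated on the level set.

The functions $\bar u-s$ and $\tau+f_s$ define the same hypersurface. So along it, on $\ker\partial\bar u$, we have
$$dd^c\bar u=(2\xi\bar u)\,(\beta+dd^cf_s).$$
On the same subspace, $\omega[\bar u]=dd^c\bar u+b\w b^c$ is positive. Since $\ker\partial\bar u$ is complementary to $\xi$, we obtain an inequality of forms on $B$:
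\begin{equation}\label{level}
\beta+dd^cf_s\ \ge\ (\partial_sf_s)\,b\w b^c .
\end{equation}

Consider the basic function
$$q=\frac4A\int_{A/4}^{A/2}f_s\,ds .$$
If $0\le s\le A$, then $|t|\le A$ on $\{\bar u=s\}$, and so $|f_s|\le CA$ by \eqref{growth}. Integrating \eqref{level} in $s$ gives
$$\beta+dd^cq\ \ge\ -\frac4A\,(f_{A/4}-f_{A/2})\,b\w b^c\ \ge\ -C\beta .$$
By (L), $\int_D(\max q-q)\,\omega_0^n\le C$.

On $E'$ we have $\bar u\le K\le A/4$. Hence $\tau+f_s\le0$ on $E'$ for $s\ge A/4$, and so $q\le C$ on $E'$. As $E'$ has volume at least $\delta/2$, it follows that $\max q\le C$.

On the other hand, $\bar\psi$ is $\gamma$-invariant and $c\le A/4$. So there is a point $x$ with $\bar\psi(x)=A$ and $-A/2\le t(x)\le-A/4$. Then $\bar u(x)\ge A/2$. For $s\le A/2$, \eqref{growth} now gives
$$f_s(x)\ge-\tau(x)\ge\frac A{4a}-C .$$
Thus $A/(4a)-C\le\max q\le C$, and $A$ is bounded.

Finally, $e^\psi$ is locally the quotient of the plurisubharmonic function $e^{u+y}$ by the fixed positive function $e^{t+y}$. The mean value inequality in finitely many charts and the circle invariance of $\omega_0$ give
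$$\max_Me^\psi\le C\int_Me^\psi\,\omega_0^n=C\int_Me^{\bar\psi}\,\omega_0^n\le C .$$
This proves the theorem. \hfill$\Box$

\section{The Calabi problem}

\subsection{Higher order estimates}

\begin{prop}\label{p:estimates}
Suppose that $\omega=\omega_{\theta_0+d\psi}>0$, $\min\psi=0$ and $\omega^n=e^F\omega_0^n$, where $F$ lies in a bounded subset of $C^\infty(M)$. Then $\psi$ lies in a bounded subset of $C^\infty(M)$, and $\omega\ge C^{-1}\omega_0$.
\end{prop}

\begin{proof}
Put $h=e^\psi$. By Theorem~\ref{thm:harnack}, $1\le h\le C$. Locally write $\theta_0=d\log\phi_0$ and $\phi=h\phi_0$. Then $\tilde\omega_0=dd^c\phi_0=\phi_0\,\omega_0$ and $\tilde\omega=dd^c\phi=\phi_0\,\chi$ are K\"ahler, where
\begin{equation}\label{chi}
\chi:=h\omega=h\omega_0+dd^ch+\theta_0\w d^ch+dh\w\theta_0^c,\qquad\chi^n=e^Fh^n\omega_0^n .
\end{equation}
Let $S=\tr_{\omega_0}\chi$, $S'=\tr_\chi\omega_0$ and $\Delta=\tr_\chi dd^c$. These are globally defined on $M$.

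The Aubin--Yau inequality \cite{Yau,Siu} states that
$$\tr_{\tilde\omega}dd^c\log S\ \ge\ -\frac{\tr_{\tilde\omega_0}{\rm Ric}(\tilde\omega)}S-C\,\tr_{\tilde\omega}\tilde\omega_0,$$
where $-C$ is a lower bound for the bisectional curvature of $\tilde\omega_0$ at the point. We normalize $\phi_0$ to be $1$ at that point, so that the curvature of $\tilde\omega_0$ there is uniformly bounded. This gives
$$\Delta\log S\ \ge\ \frac{\tr_{\omega_0}dd^c(F+n\log h)-C}S-CS' .$$
The $\omega_0$-trace of \eqref{chi} shows that $\tr_{\omega_0}dd^c\log h\ge-C(1+|\partial h|^2_{\omega_0})$. Also $1/S\le S'$ and $|\partial h|_{\omega_0}^2\le S\,|\partial h|_\chi^2$. Therefore
\begin{equation}\label{AY}
\Delta\log S\ \ge\ -C\big(S'+|\partial h|^2_\chi\big).
\end{equation}

Now take the $\chi$-trace of \eqref{chi}. Using $h\ge1$ and $|\theta_0|^2_\chi\le CS'$, we get
$$\Delta h\ \le\ n-\tfrac12S'+C_0|\partial h|_\chi^2 .$$
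The function $v=e^{-(C_0+1)h}$ is bounded above and below by positive constants, and
$$\Delta v\ \ge\ (C_0+1)\,v\,\big(\tfrac12S'+|\partial h|_\chi^2-n\big).$$
Together with \eqref{AY}, this gives $\Delta(\log S+C_3v)\ge S'-C$ for a large constant $C_3$. At a maximum of $\log S+C_3v$ we thus have $S'\le C$. At that point $S\le C(S')^{n-1}\chi^n/\omega_0^n\le C$. So $S\le C$ on $M$, and by \eqref{chi} the metrics $\omega$ and $\omega_0$ are uniformly equivalent.

In local charts, $\phi$ and its Laplacian are now bounded, so $\phi$ is bounded in $C^{1,\nu}$. Hence $\det(\phi_{j\bar k})$ is bounded in $C^\nu$, and it is bounded away from $0$. For plurisubharmonic functions with bounded Laplacian, these conditions imply an interior $C^{2,\nu'}$ bound for some $\nu'>0$ \cite{Wang}. Schauder estimates then bound all higher derivatives.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Write $\mu=e^F\omega_0^n$. For $s\in[0,1]$, consider the equation
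$$\omega_{\theta_0+d\psi}>0,\qquad\omega_{\theta_0+d\psi}^n=\lambda_s\,e^{sF}\omega_0^n$$
for a function $\psi$ and a constant $\lambda_s>0$. It is solvable for $s=0$. The set of $s$ for which it is solvable is open, by Lemma~\ref{l:linear}, the implicit function theorem and elliptic regularity. By Lemma~\ref{l:comparison}, any solution satisfies $|\log\lambda_s|\le\max|F|$. Proposition~\ref{p:estimates} then shows that this set is closed. So \eqref{CY} has a solution $(\theta,\lambda)$.

Uniqueness follows from Lemma~\ref{l:comparison}. The same lemma gives
$$\min_M\ \omega_{\theta'}^n/\mu\ \le\ \lambda\ \le\ \max_M\ \omega_{\theta'}^n/\mu$$
for every $\theta'\in\fa$ with $\omega_{\theta'}>0$. Equality holds for $\theta'=\theta$, which proves \eqref{minmax}. \hfill$\Box$

\begin{cor}\label{c:ricci}
Let $M$ and $\fa$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item[\rm(a)] Every real $(1,1)$-form in the first Bott--Chern class of $M$ is the Chern--Ricci form of a unique LCK metric with potential and Lee class $\fa$. In particular, if this class vanishes, there is a unique Chern--Ricci flat metric of this kind.
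\item[\rm(b)] A group of biholomorphisms which fixes $\fa$ and preserves a smooth positive volume form acts by isometries of an LCK metric with potential and Lee class $\fa$.
\end{enumerate}
\end{cor}

\begin{proof}
We normalize the first Bott--Chern class so that it consists of the Chern--Ricci forms of Hermitian metrics. Each of its elements is then locally $-dd^c\log\mu$, for a volume form $\mu$ which is unique up to a constant factor. So (a) restates Theorem~\ref{thm:A}. Part (b) follows from uniqueness.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

For $s>0$, let $\lambda(s)$ be the constant given by Theorem~\ref{thm:A} for the class $s\fa$. We have to show that $\lambda(s)=1$ for exactly one $s$.

Let $\theta\in s\fa$ be the solution of \eqref{CY}. For $p>0$,
$$\omega_{p\theta}=p\,\omega_\theta+p(p-1)\,\theta\w\theta^c .$$
If $p\ge1$, then $\omega_{p\theta}\ge p\,\omega_\theta$, and \eqref{minmax} gives $\lambda(ps)\ge p^n\lambda(s)$. Hence $\lambda$ is strictly increasing, and it tends to $0$ as $s\to0$ and to $\infty$ as $s\to\infty$. As $p\to1$, the forms $\omega_{p\theta}$ converge uniformly to $\omega_\theta$, so \eqref{minmax} also shows that $\lambda$ is continuous. It therefore takes the value $1$ exactly once.

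If $n\ge3$, Theorem~\ref{thm:embedding} shows that $\mathcal P(M)$ is stable under multiplication by positive numbers. If in addition $b_1(M)=1$, then $\mathcal P(M)$ is a single open half-line, and the last assertion follows. \hfill$\Box$

\end{document}
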